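\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\home}{\operatorname{home}}

\title{Decremental Approximate All-Pairs Shortest Paths:\\ Constant Stretch in Near-Linear Time Against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider approximate all-pairs shortest paths under edge deletions, in undirected $n$-node $m$-edge graphs with polynomially bounded weights. Against an adaptive adversary, the fastest published algorithm with constant stretch is that of Haeupler, Long, and Saranurak [FOCS 2024]. For any fixed $\delta>0$ it takes $O(mn^{\delta})$ total time, which is polynomial time per deletion. We remove this polynomial overhead on all but very sparse graphs. For every fixed $\delta>0$ we obtain the following against an adaptive adversary.
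\begin{enumerate}
\item[(1)] A decremental distance oracle with constant stretch, $O(\log\log n)$ query time, and expected total update time $O(m\log n+n^{1+\delta})$. For $m\ge n^{1+\delta}$ this is optimal up to one logarithmic factor.
\item[(2)] A decremental emulator with stretch $O(\delta^{-6})$ and the same update time, which undergoes only $O(n^{1+\delta})$ expected edge changes \emph{in total}, however large $m$ is. It yields a fully dynamic emulator with constant stretch, expected size $O(n^{1+\delta})$, and $O(\log^2 n)$ expected amortized update time.
\end{enumerate}
The stretch guarantees hold with certainty. We use two techniques. The first is to work on a hidden sample of the edges and to publish only a \emph{cover with a short history}, which reveals too little for the sample to be attacked. The second is a \emph{silent filter}, a randomized structure that finds the few edges needing attention but has no influence on the output.
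\end{abstract}

\section{Introduction}

A dynamic graph algorithm maintains information about a graph that changes over time. Random sampling is one of the main tools for making such algorithms fast, but it usually requires an \emph{oblivious} adversary, who fixes all updates in advance. An \emph{adaptive} adversary chooses each update after seeing the earlier answers. This is the model one needs whenever the answers affect the updates, for example when the data structure is used inside another algorithm.

\subsection{The Problem}

In \emph{decremental all-pairs shortest paths} (APSP), we are given an undirected graph $G$ with $n$ nodes, $m$ edges, and integer weights in $[1,n^{O(1)}]$. Two operations must be supported:
\begin{itemize}
\item \textsc{Delete}$(u,v)$ removes the edge $(u,v)$.
\item \textsc{Distance}$(x,y)$ returns a value between $d_G(x,y)$ and $\alpha\cdot d_G(x,y)$ for the current graph.
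\end{itemize}
The factor $\alpha$ is the \emph{stretch}. The \emph{total update time} covers the initialization and all deletions. Ideally, one algorithm would have constant stretch, near-linear total update time and fast queries, and would withstand an adaptive adversary. Chuzhoy \cite{Chu21} sets out this goal explicitly, together with path reporting.

\paragraph{Previous Results.}
Henzinger, Krinninger, and Nanongkai \cite{HKN16} gave two algorithms for unweighted graphs. One has stretch $2+\epsilon$ and total time $\tilde O(n^{5/2})$, but assumes an oblivious adversary. The other is deterministic and has stretch $1+\epsilon$, but takes $\tilde O(mn)$ time. Later work pursued both speed and adaptivity at larger stretch.

Against an oblivious adversary, Chechik \cite{Che18} and \L\k{a}cki and Nazari \cite{LN22} reached stretch $(2k-1)(1+\epsilon)$ in $mn^{1/k+o(1)}$ time, matching the static bounds of Thorup and Zwick \cite{TZ05}. Deterministic algorithms with small update time first had superconstant stretch \cite{Chu21,BGS21,CZ23}. Haeupler, Long, and Saranurak \cite{HLS24} then obtained stretch $2^{\poly(1/\delta)}$ with $O(n^\delta)$ time per update, even when insertions are allowed. In all of these results, constant stretch costs polynomial time per deletion.

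\subsection{Our Results}

Throughout, $\delta\in(0,1]$ is a constant. Hidden constants may depend on $\delta$, except in stretch bounds.

\begin{theorem}[Constant stretch in near-linear time]\label{thm:apsp}
There is a randomized decremental APSP algorithm with stretch $2^{\poly(1/\delta)}$ and worst-case query time $O(\log\log n)$. Its answers are always correct. Against an adaptive adversary, its expected total update time is $O(m\log n+n^{1+\delta})$.
\end{theorem}

Thus, at every polynomial density $m\ge n^{1+\delta}$, constant stretch costs only $O(\log n)$ amortized time per edge. To our knowledge, no adaptive algorithm with constant stretch was known to run in $m^{1+o(1)}$ time at any density, including $m=\Theta(n^2)$. Table~\ref{tab} gives a comparison.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Total update time & Stretch & Adaptive?\\
\hline
\cite{HKN16} (unweighted) & $\tilde O(n^{5/2})$ & $2+\epsilon$ & No\\
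\cite{Che18,LN22} & $mn^{1/k+o(1)}$ & $(2k-1)(1+\epsilon)$ & No\\
\hline
\cite{HKN16} (unweighted) & $\tilde O(mn)$ & $1+\epsilon$ & Yes (deterministic)\\
\cite{Chu21} & $\tilde O(m^{1+\delta})$ & $(\log n)^{2^{O(1/\delta)}}$ & Yes (deterministic)\\
\cite{BGS21} & $m^{1+o(1)}$ & $n^{o(1)}$ & Yes (deterministic)\\
\cite{HLS24} & $O(mn^{\delta})$ & $2^{\poly(1/\delta)}$ & Yes (deterministic)\\
\textbf{This paper} & $O(m\log n+n^{1+\delta})$ & $2^{\poly(1/\delta)}$ & Yes\\
\hline
\end{tabular}
\caption{Decremental APSP for constant $\epsilon$, $\delta$ and $k$.}\label{tab}
\end{table}

\paragraph{Emulators with Sublinear Recourse.}
An \emph{$\alpha$-emulator} of $G$ is a weighted graph $M$ on the same nodes with $d_G\le d_M\le\alpha\, d_G$. The \emph{recourse} of a dynamic emulator is the total number of edges inserted into it or deleted from it, counting the initial edges. Theorem~\ref{thm:apsp} follows by running the oracle of \cite{HLS24} on the following emulator.

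\begin{theorem}[Decremental emulator]\label{thm:emu}
There is a randomized algorithm that always maintains an $O(\delta^{-6})$-emulator of a decremental graph. Against an adaptive adversary who sees the emulator, the expected recourse is $O(n^{1+\delta})$ and the expected total update time is $O(m\log n+n^{1+\delta})$.
\end{theorem}

No \emph{spanner} (an emulator that is a subgraph) can have such small recourse. The adversary can keep deleting spanner edges until the graph is empty, which forces $\Omega(m)$ changes.

\begin{corollary}[Fully dynamic emulator]\label{cor:full}
Under insertions and deletions made by an adaptive adversary, starting from the empty graph, one can maintain an $O(\delta^{-6})$-emulator of expected size $O(n^{1+\delta})$ in $O(\log^2 n)$ expected amortized update time.
\end{corollary}

\paragraph{Limitations.}
Our algorithms are not deterministic. The adversary may be computationally unbounded and sees every output, but it does not see our random bits or running times. We report distances, not paths. The stretch in Theorem~\ref{thm:apsp} is a large constant, inherited from \cite{HLS24}, and we gain nothing on graphs with $n^{1+o(1)}$ edges.

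\subsection{Techniques}

Let $q=n^{1/k}$ for a large constant $k$, and assume that $G$ is unweighted. We can afford $\poly(q)$ time per node, but only $O(\log n)$ time per edge. So we do all expensive work on a random subgraph $H$ containing a $1/\poly(q)$ fraction of the edges.

Call an edge of $G$ \emph{exposed} if, at some time before its deletion, its endpoints are more than $2k-1$ apart in $H$. For a fixed deletion sequence, only $n\poly(q)$ edges are exposed. This is a version of the sampling lemma of Karger, Klein, and Tarjan \cite{KKT95}. Two obstacles remain. An adversary who learns $H$ can delete it and expose every other edge. In addition, we have to find the exposed edges without checking all edges $\poly(q)$ times.

\paragraph{A Cover with a Short History.}
We never publish $H$. We publish only a neighborhood cover of $H$, which is a family of low-diameter clusters containing every small ball. Our cover changes only $n\poly(q)$ times, regardless of the number of edges of $H$. Its history therefore has a short description. The history determines everything the adversary does, so we can apply the sampling lemma with a union bound over all histories. Description-length arguments of this kind come from adaptive data analysis \cite{DFH15}.

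The cover cuts off slowly growing balls and recurses on them, in the style of \cite{AP90,CLRS20,Chu21}. To notice when a ball has become small, we estimate ball sizes from hidden node samples, as in \cite{Coh97}. These samples are protected by the same argument, one scale at a time. A sample triggers an action only at a node whose ball passed the test at the previous scale. The action removes that ball, so there can be only few actions.

\paragraph{A Silent Filter.}
The emulator represents each cluster by a shallow tree. It also contains every edge $(u,v)$ of $G$ for which $v$ has left the cluster responsible for $u$. This rule depends only on the published cover, but evaluating it for all edges is too slow.

We therefore maintain a Thorup--Zwick-style structure on $H$ which gives most edges a \emph{witness}, a node close to both endpoints. An edge with a witness cannot trigger the rule, so we evaluate the rule only for the few edges without one. The result is the same for every choice of the witnesses. In other words, this step is pseudo-deterministic \cite{GG11}. The adversary learns nothing about the witnesses, and each edge changes its witness only $O(\log n)$ times in expectation.

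\subsection{Related Work}

Baswana, Khurana, and Sarkar \cite{BKS12} maintain constant-stretch spanners in polylogarithmic time against an oblivious adversary. Against an adaptive adversary, polylogarithmic time was known for polylogarithmic stretch \cite{BBG22}, while constant stretch required polynomial time \cite{BSS22,CP25}. Beimel et al.\ \cite{BKM22} use differential privacy to hide the randomness of a dynamic algorithm. Their generic transformation has polynomial overhead.

Bounds of the form ``near-linear in $m$ plus a function of $n$'' are known for static distance oracles \cite{Wul12} and for decremental connectivity \cite{Tho99,AKL23}. The connectivity algorithms also work on a hidden edge sample, and they are the closest precedent for our approach. There the correct answers are unique and reveal nothing about the sample. Approximate distances lack this property.

For stretch close to $2$ and for near-additive stretch, see \cite{DFNV24,KRS26}.

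\section{Background}

\subsection{Basic Definitions}

We write $B_G(v,r)$ for the set of nodes within distance $r$ of $v$ in the current graph $G$. Emulators may have parallel edges.

We may assume that the adversary is deterministic, by fixing its coins. Our algorithms break ties by index, and they output the changes caused by a deletion in a fixed order.

In Sections~\ref{sec:cover} and~\ref{sec:emu}, $k\ge30$ is a constant integer, $N$ is the number of nodes of an unweighted simple graph, and
\[ q=\lceil N^{1/k}\rceil . \]
We assume that $N$ is sufficiently large in terms of $k$. Then $q$ exceeds any fixed multiple of $\log N$, and in particular $q\ge100\ln N$.

We use the following standard facts. A graph on $N$ nodes with no cycle of length at most $2k$ has at most $N^{1+1/k}+N\le 2Nq$ edges (see \cite{ADD93}). A binomial variable $Y$ with mean $\mu$ satisfies $\Pr[Y\le\mu/2]\le e^{-\mu/8}$, and $\Pr[Y\ge R]\le2^{-R}$ for $R\ge6\mu$.

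\subsection{Two Known Data Structures}

\begin{lemma}[Even--Shiloach tree \cite{ES81}]
In a decremental unweighted graph with $N$ nodes and $m$ edges, all distances up to $r$ from a source can be maintained explicitly and deterministically in $O(r(N+m))$ total time.
\end{lemma}

We call this an \emph{ES-tree}. By adding an artificial root, we may use a set of sources. A node, including a source, is removed by deleting its edges.

\begin{theorem}[{\cite[Theorem 1.1]{HLS24}}]\label{thm:hls}
For every constant $\epsilon\in(0,1]$ there is a deterministic fully dynamic distance oracle for undirected $n$-node graphs with polynomially bounded positive integer weights. It has stretch $2^{\poly(1/\epsilon)}$, update time $O(n^\epsilon)$, and query time $O(\log\log n)$. Initialization on a graph of size $m_0$ takes $O(m_0^{1+\epsilon})$ time.
\end{theorem}

\section{A Neighborhood Cover with a Short History}\label{sec:cover}

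\begin{definition}[Cover]
A \emph{$(t,\Delta)$-cover} of a decremental graph $H$ is a family of node sets, called \emph{clusters}, together with a cluster $\home(u)$ for every node $u$. After the initialization and after each deletion, it must satisfy:
\begin{enumerate}
\item[(1)] $B_H(u,t)\subseteq\home(u)$ for every node $u$;
\item[(2)] $d_H(x,y)\le\Delta$ whenever $x$ and $y$ lie in a common cluster.
\end{enumerate}
A cluster may be created at any time, and afterward it only loses nodes. A \emph{change} is a node joining a newly created cluster, leaving a cluster, or receiving a new home.
\end{definition}

\begin{proposition}[Main result of Section~\ref{sec:cover}]\label{prop:cover}
Let $H$ have $N$ nodes and maximum degree at most $D$, where $D\ge1$, and let $t$ be a constant positive integer. There is a randomized algorithm that maintains a $(t,20k^3t)$-cover of $H$ until it possibly aborts. In every execution:
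\begin{itemize}
\item there are $O(Nq^7)$ changes, and each node receives a new home $O(q^4)$ times;
\item the total time is $O(NDq^{11})$.
\end{itemize}
Against an adaptive adversary who knows $H$ and sees all changes, the algorithm aborts with probability at most $N^{-10}$.
\end{proposition}

\subsection{Algorithm Description}

\paragraph{Instances.}
An \emph{instance} consists of a shrinking node set $K$, some of whose nodes are \emph{terminals}. Its \emph{size} $\nu$ is the initial value of $|K|$. We write $d_K$ and $B_K$ for distances and balls in the current induced graph $H[K]$. A node removed from $K$ is at infinite distance from every node.

Each node is a terminal of exactly one instance, and that instance provides its home. We maintain the invariant
\begin{equation}\label{eq:inv}
B_H(u,t)\subseteq K\qquad\text{for every terminal $u$ of the instance.}
\end{equation}
It implies $B_H(u,t)=B_K(u,t)$. At the start there is one instance, which has all nodes as terminals. A deletion is passed to every instance containing both endpoints.

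An instance is \emph{small} if $\nu\le q^2$. For each terminal $u$, a small instance maintains the cluster $\home(u)=B_K(u,t)$ with an ES-tree. The rest of the description concerns \emph{large} instances, which have $\nu>q^2$.

\paragraph{Samples.}
Set $\ell=\lceil\log_q\nu\rceil-2$, so that $1\le\ell\le k$. Set $g=q^4$ and
\[ s_i=q^{\ell+2-i},\qquad r_i=2k^2t\cdot i\qquad(0\le i\le\ell). \]
Note that $s_1<\nu\le s_0$ and $s_\ell=q^2$. For each \emph{level} $i\in\{1,\dots,\ell\}$ we draw $g$ \emph{groups}. Each group consists of $s_i$ independent uniform samples from the initial set $K$. Samples are always counted with multiplicity.

A node $v\in K$ is \emph{rich} at level $i$ if at least $g/2$ groups of that level have a sample in $B_K(v,r_i)$. Otherwise it is \emph{poor} at level $i$. We call the $gq^2$ samples of level $\ell$ the \emph{top samples}, and we put $\rho=r_\ell\le2k^3t$.

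\paragraph{Rounds.}
After its creation, and after every deletion in $H[K]$, the instance repeats the following \emph{round} until it stops.
\begin{enumerate}
\item If some node is poor at some level, let $i$ be the lowest such level and let $v$ be the first node that is poor at level $i$. Call \textsc{Split}$(v,i)$.
\item Otherwise, start a new epoch if one is due, and stop.
\end{enumerate}

\paragraph{Splits.}
In \textsc{Split}$(v,i)$, let $B_j=B_K(v,\,r_{i-1}+2tj)$ for $j\ge0$. Find by breadth-first search the least $j\ge1$ with
\[ |B_j|\le q^{1/k}\,|B_{j-1}|. \]
If $|B_j|>\nu/q$, the whole algorithm aborts. Otherwise, create a child instance on $B_j$, and transfer to it all terminals in $B_K(v,\,r_{i-1}+2tj-t)$. Then remove $B_{j-1}$ from $K$ and from the clusters of the current instance.

\paragraph{Epochs.}
At the start of an epoch, the instance empties its old clusters. It greedily chooses a maximal set of \emph{centers} in $K$ with pairwise $d_K$-distance more than $2\rho$. For every center $c$ it creates the cluster $B_K(c,3\rho)$. Each terminal receives as its home the cluster of a center within distance $2\rho$. During the epoch, these clusters lose only the nodes that are removed from $K$.

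A node $u\in K$ has \emph{lost} a top sample $z$ if $d_K(u,z)\le7\rho$ held at the start of the current epoch and $d_K(u,z)>9\rho$ holds now. A new epoch is \emph{due} if none has been started yet, or if some $u\in K$ has lost at least $g/2$ top samples.

\subsection{Analysis}

\begin{lemma}[Splits]\label{lem:split}
The following hold.
\begin{enumerate}
\item[(a)] The ball $B_j$ chosen in \textsc{Split}$(v,i)$ is contained in $B_K(v,r_i)$.
\item[(b)] Invariant \eqref{eq:inv} is maintained.
\item[(c)] An instance completes at most $2s_{i-1}$ splits at level $i$.
\item[(d)] The recursion has depth less than $k$, and the sizes of all instances sum to at most $kNq$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If no $j\le k^2$ qualified, we would have $|B_{k^2}|>q^k\ge N$, which is impossible. Moreover, $B_{k^2}=B_K(v,r_i)$.

(b) A transferred terminal $u$ has $B_H(u,t)=B_K(u,t)\subseteq B_j$. Any other terminal is at distance more than $r_{i-1}+2tj-t$ from $v$, so its ball of radius $t$ avoids $B_{j-1}$. Edge deletions only shrink balls.

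(c) Every split removes a node, so there are at most $\nu\le s_0$ splits at level $1$. For $i\ge2$, the node $v$ is rich at level $i-1$. The removed set contains $B_0=B_K(v,r_{i-1})$, and hence at least $g/2$ of the $gs_{i-1}$ samples of level $i-1$. No sample is removed twice.

(d) A child has size at most $\nu/q$, and $N\le q^k$, which bounds the depth. The sets removed from one instance are disjoint, so its children have total size at most $q^{1/k}\nu$. Thus the instances at depth $a<k$ have total size at most $Nq^{a/k}\le Nq$.
\end{proof}

Whenever a round reaches Step 2, no node is poor. At such a moment,
\begin{equation}\label{eq:near}
\text{every node of $K$ has at least $g/2$ top samples within $d_K$-distance $\rho$.}
\end{equation}

\begin{lemma}[Epochs]\label{lem:epoch}
An instance has at most $4q^4+1$ epochs, and each epoch has at most $2q^2$ clusters.
\end{lemma}

\begin{proof}
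The balls of radius $\rho$ around the centers are disjoint. By \eqref{eq:near}, each contains at least $g/2$ of the $gq^2$ top samples. This bounds the number of clusters.

Suppose that an epoch ends because of a node $u$. Let $z$ be a sample that $u$ has lost, and let $z'$ be a top sample now within distance $\rho$ of $u$. Distances in $H[K]$ never decrease. So $d_K(z,z')\le7\rho+\rho$ at the start of the epoch, whereas now $d_K(z,z')>9\rho-\rho$. There are at least $g^2/4$ such ordered pairs $(z,z')$. Each of the $g^2q^4$ ordered pairs of top samples crosses the threshold $8\rho$ at most once. Hence at most $4q^4$ epochs end.
\end{proof}

\begin{lemma}[Correctness]
Until it aborts, the algorithm maintains a $(t,20k^3t)$-cover.
\end{lemma}

\begin{proof}
For small instances both conditions are immediate from \eqref{eq:inv}. Consider a large instance that has stopped.

Let $u$ be a terminal. At the start of the current epoch, $B_H(u,t)=B_K(u,t)$ was contained in the home of $u$, because $2\rho+t\le3\rho$. Since then the ball has only shrunk, and by \eqref{eq:inv} none of its current nodes has left $K$. This gives condition (1).

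Let $x$ and $y$ lie in a common cluster. At the start of the epoch, $d_K(x,y)\le6\rho$. By \eqref{eq:near}, at least $g/2$ top samples are now within $\rho$ of $y$, and all of them were within $7\rho$ of $x$ at the start of the epoch. No new epoch is due, so $x$ has not lost all of them. Hence $d_H(x,y)\le9\rho+\rho\le20k^3t$.
\end{proof}

\begin{lemma}[Changes and running time]
The bounds on changes and time in Proposition~\ref{prop:cover} hold.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:epoch}, an instance of size $\nu$ makes $O(\nu q^6)$ changes, and it assigns $O(q^4)$ homes to each terminal. A node is a terminal of at most $k$ instances over time. Lemma~\ref{lem:split}(d) now gives the bounds on changes.

A small instance takes $O(\nu Dq^2)$ time. A large instance runs an ES-tree in $H[K]$ from each group and from each top sample. These are $O(q^6)$ trees of depth at most $9\rho=O(1)$, and they cost $O(\nu Dq^6)$ in total. From the distance changes in these trees we maintain, for every node, the number of nearby groups at each level and the number of lost samples. The poor nodes are kept in heaps.

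Starting an epoch takes $O(q^2)$ breadth-first searches, plus $O(\nu q^6)$ time to record which top samples are within $7\rho$ of which nodes. All epochs together cost $O(\nu Dq^{10})$. A split costs $O(D|B_j|)$, which we charge to the child. An aborted split costs $O(ND)$. Summing over all instances gives $O(NDq^{11})$.
\end{proof}

\begin{lemma}[Abort probability]\label{lem:abort}
The algorithm aborts with probability at most $N^{-10}$.
\end{lemma}

\begin{proof}
There are at most $N^2$ instances. Draw an independent random string for each in advance, indexed by order of creation. Fix an index and a level $i$, and condition on all randomness except the level-$i$ samples of that instance. The initial set $K$ of the instance is then fixed, and these samples are still independent and uniform in it. We bound the probability of an abort in a level-$i$ split of this instance.

Define the \emph{record} of an execution as follows. For every call \textsc{Split}$(v,i)$ by the instance, it lists the number of the round and the node $v$. If $i=\ell$, it also lists the rounds in which an epoch starts.

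\emph{The record determines the execution}, apart from the hidden ES-trees and counters that belong to level $i$. This follows by induction over time. In each round, the fixed samples decide whether a level below $i$ has a poor node. If none does, the record tells whether level $i$ has one, and which node is chosen. If level $i$ has none either, the higher levels are decided by fixed samples. Whether an epoch starts is decided by fixed samples if $i<\ell$, and by the record if $i=\ell$. The effect of a split or of a new epoch depends only on $H[K]$ and the terminals. Finally, all other instances and the adversary act deterministically on what has happened so far.

\emph{There are few records.} The instance has at most $1+\binom N2+N\le N^2$ rounds. By Lemmas~\ref{lem:split}(c) and~\ref{lem:epoch}, a record has at most
\[ (2s_{i-1}+1)+(4q^4+1)\le5q^2s_i \]
entries, where we use $s_{i-1}=qs_i$ and $s_i\ge q^2$. An entry, or a blank used for padding, takes at most $N^4$ values. So there are at most $\exp(20q^2s_i\ln N)$ records.

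Fix a record whose execution aborts in a level-$i$ split of the instance. It determines the ball $B_j$ of that split, which has more than $\nu/q$ nodes. If this record occurs, then the node $v$ of that split is poor at level $i$. By Lemma~\ref{lem:split}(a), more than $g/2$ groups then avoid the fixed set $B_j$. Each group does so independently with probability at most $e^{-s_i/q}$. The record therefore occurs with probability at most
\[ 2^g\exp\Big(-\frac{gs_i}{2q}\Big)\le\exp\Big(-\frac{gs_i}{4q}\Big)=\exp\Big(-\frac{q^3s_i}{4}\Big). \]
Since $q\ge100\ln N$, a union bound over the records gives at most $\exp(-5q^2s_i\ln N)\le N^{-20}$. A further union bound over instances and levels finishes the proof.
\end{proof}

This proves Proposition~\ref{prop:cover}.

\section{$O(m\log n+n^{1+\delta})$-Total Time Emulator and APSP Algorithms}\label{sec:emu}

We first treat unweighted graphs with a degree bound.

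\begin{proposition}[Main result of Section~\ref{sec:emu}]\label{prop:emu}
Let $G$ be an unweighted decremental graph with $N$ nodes and maximum degree at most $d$. There is a randomized algorithm that always maintains a $320k^6$-emulator of $G$. Against an adaptive adversary, the expected recourse is $O(Nq^{20})$ and the expected total time is $O(Nd\log N+Nq^{25})$.
\end{proposition}

Section~\ref{sec:def} defines the emulator, and Section~\ref{sec:exposed} bounds the number of edges of $G$ that it has to keep. Section~\ref{sec:filter} shows how to find these edges quickly. Section~\ref{sec:together} completes the proofs of the proposition and of the main theorems.

\subsection{The Emulator}\label{sec:def}

Set
\[ h=2k-1,\quad t=4kh,\quad \Delta=20k^3t\le160k^5,\quad p=q^{-11},\quad D=6pd+20\log_2N. \]
Sample each initial edge of $G$ independently with probability $p$. Let $H$ be the graph of sampled edges that have not been deleted. If $H$ initially has a degree above $D$, we abort. This has probability at most $N2^{-D}\le N^{-19}$.

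Otherwise we maintain a $(t,\Delta)$-cover of $H$ by Proposition~\ref{prop:cover}, which takes time
\[ O(NDq^{11})=O(Nd+Nq^{12}). \]
The emulator $M$ has two kinds of edges.

\paragraph{Released Edges.}
Orient the edges of $G$ arbitrarily. After the initialization, and after the cover has processed each deletion, we apply the following rule.
\begin{quote}
\textbf{Release rule.} Release every present edge $(u,v)$ with $v\notin\home(u)$.
\end{quote}
A released edge belongs to $M$, with weight $1$, until it is deleted from $G$.

\paragraph{Cluster Edges.}
When a cluster is created, we place its members at the leaves of a tree of depth $k$ in which every tree node has at most $q$ children. Each tree node that still has a member below it has one such member as its \emph{representative}. We join the representative of each tree node to that of its parent by an edge of weight $\Delta$, omitting loops.

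When a member leaves the cluster, only the tree nodes above it can need a new representative. We update these from the bottom up, taking the representative of a child whenever one exists. This changes $O(q)$ edges. Hence the cluster edges cause $O(Nq^8)$ recourse in total.

\medskip
If we ever abort, we remove the cluster edges and release all present edges. From then on $M=G$.

\begin{lemma}[Stretch]\label{lem:stretch}
$M$ is always a $320k^6$-emulator of $G$.
\end{lemma}

\begin{proof}
The endpoints of a cluster edge are within distance $\Delta$ in $H\subseteq G$. Hence $d_M\ge d_G$. An edge $(u,v)$ of $G$ that is not released has both endpoints in $\home(u)$. They are then joined by at most $2k$ cluster edges, of total weight at most $2k\Delta\le320k^6$.
\end{proof}

\subsection{Few Edges Are Exposed}\label{sec:exposed}

An edge $(u,v)$ is \emph{exposed} if, at some time before an abort, it is present in $G$ and $d_H(u,v)>h$. Every edge released by the rule is exposed, because $v\notin\home(u)$ implies $d_H(u,v)>t\ge h$. Put $X=Nq^{20}$.

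\begin{lemma}[Fixed sequences]\label{lem:fixed}
For a fixed deletion sequence, at least $X$ edges are exposed with probability at most $\exp(-Nq^9/8)$.
\end{lemma}

\begin{proof}
Process the edges in reverse order of deletion, beginning with those that are never deleted, and build a graph $F$ that is initially empty. Call the current edge \emph{needed} if its endpoints are more than $h$ apart in $F$. Then reveal whether it is sampled, and add it to $F$ if it is both needed and sampled.

As long as an edge $e$ is present in $G$, all sampled edges processed before $e$ are present in $H$. So every exposed edge is needed.

The graph $F$ has no cycle of length at most $h+1=2k$. It therefore has at most $2Nq\le pX/2$ edges. Whether an edge is needed depends only on the coins revealed before its own. Thus the coins of the successive needed edges, padded with dummy coins, are independent with success probability $p$. If $X$ edges are needed, then the first $X$ of these coins have at most $pX/2$ successes. This has probability at most $e^{-pX/8}$, and $pX=Nq^9$.
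\end{proof}

\begin{lemma}[Adaptive sequences]\label{lem:adaptive}
Against an adaptive adversary who sees $M$ and the cover, fewer than $X$ edges are exposed with probability at least $1-N^{-10}$.
\end{lemma}

\begin{proof}
The \emph{history} of an execution lists all changes of the cover, and the abort if there is one. Each entry also states how many deletions in $G$ preceded it. By Proposition~\ref{prop:cover}, there are always $O(Nq^7)$ entries, each of $O(\log N)$ bits. So there are at most $\exp(Nq^8)$ histories.

The emulator is a function of the history so far and of the deletions so far. The next deletion is a function of what the adversary has seen. By induction, the history determines the whole deletion sequence up to the abort, if any.

Thus the sequence always belongs to a family of at most $\exp(Nq^8)$ sequences, and this family does not depend on $H$. By Lemma~\ref{lem:fixed}, the probability that some sequence in the family exposes $X$ edges is at most $\exp(Nq^8-Nq^9/8)\le N^{-10}$.
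\end{proof}

\subsection{The Silent Filter}\label{sec:filter}

Evaluating the release rule for all edges at $u$ whenever $\home(u)$ changes would cost $\poly(q)$ time per edge. The next lemma lets us skip almost all of these checks.

\begin{lemma}[Filter]\label{lem:filter}
There is a randomized algorithm that permanently \emph{flags} some edges of $G$, with the following guarantees.
\begin{enumerate}
\item[(a)] In every execution, each present unflagged edge $(u,v)$ satisfies $d_H(u,v)\le t$.
\end{enumerate}
If $H$ and the deletion sequence are independent of the random bits of this algorithm, then in addition:
\begin{enumerate}
\item[(b)] with probability at least $1-N^{-10}$, every flagged edge is exposed;
\item[(c)] the expected total time is $O(Nd\log N+NDq^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Lists and pivots.} Order the nodes uniformly at random, and let $b=q^2$. For $0\le r\le2kh$, let $L_r(v)$ consist of the first $b$ nodes of $B_H(v,r)$, or of the whole ball if it is smaller. For $0\le i<k$, the \emph{pivot} $\pi_i(u)$ is the first node of $L_{2ih}(u)$. Balls only shrink, so a node leaves $L_r(v)$ only when it leaves $B_H(v,r)$.

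\emph{Witnesses.} A \emph{witness} for an edge $(u,v)$ is an index $i<k$ with
\[ \pi_i(u)\in L_{(2i+1)h}(v). \]
To \emph{test} an edge, we try all $k$ indices. If there is a witness, we store it and link the edge to the corresponding list entry. If there is none, we flag the edge.

Initially we test all edges. After a deletion, we update the lists and do the following for the present unflagged edges:
\begin{itemize}
\item If some pivot of $u$ has changed, we test every edge $(u,v)$ again.
\item If no pivot of $u$ has changed, but the entry linked to $(u,v)$ has left its list, we flag $(u,v)$.
\end{itemize}

\emph{Proof of (a).} Every present unflagged edge has a witness $i$. Hence $d_H(u,v)\le2ih+(2i+1)h\le t$.

\emph{Proof of (b).} Fix $H$ and the deletion sequence. Consider a time and an edge $(u,v)$ with $d_H(u,v)\le h$. For every $i<k$,
\begin{equation}\label{eq:nest}
B_H(u,2ih)\subseteq B_H(v,(2i+1)h)\subseteq B_H(u,(2i+2)h).
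\end{equation}
The first inclusion shows that $\pi_i(u)$ lies in $B_H(v,(2i+1)h)$. So the edge is not flagged at this time by the second rule above.

Since $|B_H(u,0)|=1$ and $|B_H(u,2kh)|\le q^k$, there is an $i<k$ for which the third ball in \eqref{eq:nest} is at most $q$ times as large as the first. This $i$ does not depend on the random order. If $i$ is not a witness, then the first $b$ nodes of the middle ball all lie outside the first ball. The probability of this is at most $(1-1/q)^b\le e^{-q}\le N^{-100}$. A union bound over at most $N^4$ pairs of an edge and a time proves (b).

\emph{Proof of (c).} Fix $v$ and $r$. Number the nodes of the initial ball $B_H(v,r)$ in reverse order of their departure from the ball, breaking ties by index. While node $j$ is in the ball, so are nodes $1,\dots,j$. Hence node $j$ ever appears in $L_r(v)$ with probability at most $b/j$, and it is ever the first node of that list with probability at most $1/j$. In expectation, each list therefore changes $O(b\log N)$ times and each pivot changes $O(\log N)$ times.

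For $r\ge1$, the list $L_r(v)$ consists of the first $b$ nodes in the union of the lists $L_{r-1}(x)$, where $x$ ranges over $v$ and its neighbors in $H$. We keep this union, with multiplicities, in a balanced search tree. After a deletion we process the radii in increasing order and pass on only net changes. A change to a list costs $O(D\log N)$, and the deletion of an edge of $H$ costs $O(b\log N)$. The expected total is $O(NDb\log^2N)=O(NDq^4)$.

We also store the lists in hash tables, so that a test takes constant expected time. Each of the at most $Nd$ edges is tested $O(\log N)$ times in expectation, and is flagged at most once.
\end{proof}

\paragraph{Implementing the Release Rule.}
We evaluate the rule only for flagged edges. A flagged edge $(u,v)$ that is not yet released is checked when it is flagged and whenever $u$ receives a new home. It is also linked to the entry of $v$ in $\home(u)$, so that we notice when $v$ leaves that cluster. By Proposition~\ref{prop:cover}, this costs $O(q^4\log N)=O(q^5)$ per flagged edge. The edges released after a deletion are sorted by index before they are output.

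\begin{lemma}[Silence]\label{lem:silent}
This implementation releases exactly the edges prescribed by the rule. In particular, $H$ and the deletion sequence are independent of the random bits of the filter, even against an adaptive adversary.
\end{lemma}

\begin{proof}
An edge $(u,v)$ with $v\notin\home(u)$ has $d_H(u,v)>t$. By Lemma~\ref{lem:filter}(a) it is flagged, whatever the bits of the filter are. So it is released at the prescribed time, and no other edge is released.

The cover never consults the filter. Once all other randomness is fixed, every output is therefore the same for all choices of the filter's bits. By induction, so is every deletion.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Proposition~\ref{prop:emu}]
The stretch is given by Lemma~\ref{lem:stretch}. By Lemma~\ref{lem:silent}, all parts of Lemma~\ref{lem:filter} apply. Combine them with Proposition~\ref{prop:cover} and Lemma~\ref{lem:adaptive}. With probability $1-O(N^{-10})$, there is no abort and fewer than $X$ edges are flagged. In that case, the flagged edges contribute $O(X)$ recourse and $O(Xq^5)=O(Nq^{25})$ time.

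In the remaining case, the flagged and released edges contribute $O(N^2)$ recourse and $O(N^2q^5)$ time, which is negligible in expectation. The cover, the cluster edges and the filter take $O(Nd\log N+Nq^{12})$ expected time, and they contribute $O(Nq^8)$ recourse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emu}]
Let $k=\lceil30/\delta\rceil$. If $n$ is bounded by a constant, output $G$ itself. Otherwise partition the edges into $O(\log n)$ classes, where class $j$ contains the $m_j$ edges with weight in $[2^j,2^{j+1})$.

For a nonempty class $j$, put $d=\lceil m_j/n\rceil$. Split each node into as few copies as possible (at least one) so that each copy carries at most $d$ edges of the class. The copies are not joined to each other. The resulting unweighted graph has $N$ nodes, where $n\le N\le3n$, and $Nd\le3(m_j+n)$.

Run Proposition~\ref{prop:emu} on this graph. Multiply the weights of its emulator by $2^{j+1}$, identify the copies of each node, and drop loops. Let $M$ be the union of the results over all classes.

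Each edge of $M$ weighs at least the distance between its endpoints in $G$. Each edge of $G$ in class $j$, of weight $w$, is spanned in $M$ by a path of weight at most $2^{j+1}\cdot320k^6\le640k^6w$. So $M$ is an $O(\delta^{-6})$-emulator.

The classes use independent randomness, so each class may regard the others as part of its adversary. Since $q^{25}=O(n^{5\delta/6})$, summing over the classes gives expected recourse $O(n^{1+\delta})$ and expected time $O(m\log n+n^{1+\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apsp}]
Maintain the emulator of Theorem~\ref{thm:emu} with parameter $\delta/2$. Its weights are polynomially bounded positive integers. Initialize the oracle of Theorem~\ref{thm:hls} with $\epsilon=\delta/2$ on the edgeless graph, and let it maintain the lightest emulator edge between each pair of nodes. All queries are passed to this oracle.

The stretch is $O(\delta^{-6})\cdot2^{\poly(1/\delta)}=2^{\poly(1/\delta)}$. The answers are a deterministic function of the emulator's past, so they tell the adversary nothing beyond what Theorem~\ref{thm:emu} allows it to see. The oracle receives $O(n^{1+\delta/2})$ updates in expectation, and each costs $O(n^{\delta/2})$.
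\end{proof}

\subsection{Fully Dynamic Emulator}

We use the standard reduction by geometric rebuilding, which was applied to spanners in \cite{BKS12}.

\begin{proof}[Proof of Corollary~\ref{cor:full}]
Let $S=\lceil n^{1+\delta/2}\rceil$ and $J=\lceil2\log_2n\rceil$. The present edges are partitioned into a buffer and sets $E_0,\dots,E_J$. New edges enter the buffer. Each $E_j$ has its own copy of the algorithm of Theorem~\ref{thm:emu}, with parameter $\delta/2$, which handles the deletions from $E_j$. We output the buffer together with all these emulators. Every edge of $G$ is spanned within its own part, so the stretch is $O(\delta^{-6})$.

After the $(cS)$-th insertion, let $j\le J$ be the largest index such that $2^j$ divides $c$. Merge the buffer and $E_0,\dots,E_j$ into a new set $E_j$, and start its algorithm with fresh random bits.

The new set has at most $2^jS$ edges, so its expected cost over its lifetime is $O(2^jS\log n)$. It is rebuilt at most once per $2^jS$ insertions. Each index $j$ therefore costs $O(\log n)$ amortized time, for a total of $O(\log^2n)$. The size of each emulator is at most its recourse, so the expected size of the output is $O(S\log n)=O(n^{1+\delta})$.
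\end{proof}

\section{Conclusion}

We showed that constant-stretch decremental APSP can be solved in $O(m\log n)$ expected total time against an adaptive adversary whenever $m\ge n^{1+\delta}$. The algorithm uses three independent sources of randomness. The node samples and the edge sample affect the output, but only through short descriptions. The random order in the filter does not affect the output at all.

Several questions remain open. Can the same time bound be achieved deterministically, or with path reporting? Both would require new ideas, since a reported path reveals edges of the hidden sample. Can the stretch of the oracle be made polynomial in $1/\delta$, as it is for the emulator, or even linear? Finally, can the emulator in Corollary~\ref{cor:full} be replaced by a spanner?

\end{document}
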